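\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prob}{Problem}[section]
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\Co}{\mathcal C}
\newcommand{\Ga}{\widehat\Gamma}
\newcommand{\Prob}{\mathsf P}
\newcommand{\Exp}{\mathsf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent{\it Proof}: }

\title{\bf On the semi-infinite period of a projective manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\noindent{\bf Abstract}. A convex superpotential $W$ is constructed for every complex projective manifold $X$. It is a renormalized limit of Newton--Okounkov data of the jet spaces of a torus bundle over $X$, and the integral of $e^{-W}$ is the renormalized volume of the space of formal disks. This integral is shown to equal $\int_X\Ga_Xe^{\omega}$ up to an exponentially small error for large ample $\omega$. For every Fano manifold it is positive and decays doubly exponentially along the negative anticanonical ray, as a class one Whittaker function does. For toric manifolds $W$ is Givental's superpotential. For complete intersections of index at least two the integral is the full $\Gamma$-central charge, with all its Gromov--Witten corrections.
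\end{quote}

\section*{Introduction}

Gerasimov, Lebedev and Oblezin \cite{GLO} identified a specialized $q$-Whittaker function with the character of a space of sections on the space of formal disks in $\PP^\ell$. They asked for a Riemann--Roch theorem on this space, and for a definition of its volume which produces the classical Whittaker function (Problems 3.1 and 4.1 there). They also suggested a general picture. Mirror symmetry should identify such a semi-infinite period with a finite-dimensional one, and the $\Gamma$-function should appear in it as a genus.

The genus in question is now known as the Gamma class, $\Ga_X=\prod_i\Gamma(1+\delta_i)$, where the $\delta_i$ are the Chern roots of $TX$. The mirror symmetric Gamma conjecture \cite{AGIS,Ir2} predicts that the integral of $e^{-W}$ over the positive real locus of a mirror $W$ is asymptotic to $\int_X\Ga_Xe^\omega$. Gamma conjecture I \cite{GGI,GH} predicts that, for Fano $X$, the solution of the quantum differential equation with these asymptotics decays at the opposite end. Such statements have been proved for toric manifolds \cite{Ir1}, Batyrev mirrors \cite{AGIS}, del Pezzo surfaces \cite{FWZ}, flag varieties \cite{Ch} and some other families, using explicit formulas special to each family. For general $X$, the class $\Ga_X$ is known to be a regularized inverse Euler class in the loop space \cite{Lu,GGI,Hu}. That is an identity of characteristic classes. It does not by itself give a volume, a positive measure or a potential.

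The main objective of this paper is to construct these objects for an arbitrary projective manifold. We count functions on the space of $k$-jets of a torus bundle over $X$, shift the polarization $\omega$ by $c_1(X)\log k$, and let $k\to\infty$. The main result, Theorem \ref{main}, says that the limit exists and has the form
$$
Z(\omega)=\int_{\RR^n}e^{-W(\omega,x)}\,dx,\qquad n=\dim X,
$$
where $W$ is convex and its tropical limit is the Newton--Okounkov body of $\omega$. Moreover, for ample $\omega$,
$$
Z(t\omega)=\int_X\Ga_X\,e^{t\omega}+O(e^{-ct}),\qquad t\to+\infty .
$$
No positivity of $c_1(X)$, group action or toric degeneration is assumed. For every Fano manifold, Theorem \ref{fano} gives the behaviour at the other end:
$$
c\,\exp(-Ce^{-t})\le Z(t\,c_1)\le C\exp(-c\,e^{-t}),\qquad t\le0 .
$$
Thus $Z$ has both of the asymptotic features which single out the class one Whittaker function.

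These results fall short of Gamma conjecture I. We identify $Z$ with a solution of the quantum differential equation only for toric Fano manifolds and for complete intersections of index at least two. We do not determine the sharp exponent in the Fano estimate. In general $W$ is a real convex function depending on auxiliary choices, and we do not claim that it is a Laurent polynomial.

The closest earlier work is Demailly's probabilistic estimate for jet differentials \cite{De}, made algebraic by Cadorel \cite{Ca}. The principle that jets of high order act like a power of the canonical bundle is Demailly's. His estimate gives the leading power of $\log k$, whereas the Gamma class lies in the lower terms. We implement the principle through Schur functors, as in \cite{Me}, and a concentration estimate for Young diagrams in the spirit of \cite{KW}. It yields an approximate monotonicity in $k$, from which the limit is obtained. Convexity comes from Okounkov's method \cite{KK,LM}. Limits of volumes for projective spaces and toric manifolds were considered in \cite{GLO2,GI}. Jets were recently used to construct rational curves in \cite{DG}. In Section 5 we go the other way, and use rational curves to construct functions on jets.

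The paper is organized as follows. In Section 1 we define the counting functions. In Section 2 we compare jets of different orders. Section 3 contains a semi-infinite Riemann--Roch theorem, and Section 4 the construction of the superpotential. Fano manifolds are treated in Section 5. In Section 6 we recover the Givental and Mellin--Barnes integrals.

\section{Counting functions on jet spaces}

Throughout, $q=e^{-\hbar}$ with $0<\hbar\le1$, and $(k)_q!=(1-q)\cdots(1-q^k)$. The letters $C,c$ denote positive constants. They may change from line to line and depend only on the geometric data fixed in this section, never on $k$ or $\hbar$.

\subsection{Jets of a torus bundle}

Let $X$ be a connected complex projective manifold of dimension $n\ge1$. Fix a lattice $\Lambda\simeq\ZZ^\rho$ with a homomorphism to ${\rm Pic}\,X$ whose image contains an ample class. Fix also an element $K\in\Lambda$ mapping to $K_X$, and put $c_1=-K$. Choosing line bundles for a basis, we regard the elements of $\Lambda$ as line bundles. Let
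$$
Y={\rm Spec}_X\bigoplus_{L\in\Lambda}L .
$$
This is a principal torus bundle over $X$, of dimension $r=n+\rho\ge2$. The invariant one-forms on $Y$ form a vector bundle $V$ on $X$, with
$$
0\to\Omega_X\to V\to\CO_X^{\oplus\rho}\to0,\qquad \det V=K .
$$

Let $Y_k$ be the space of maps ${\rm Spec}\,\CC[t]/(t^{k+1})\to Y$. The ring $R_k=\CO(Y_k)$ is a domain, graded by $L\in\Lambda$ and by the weight $w$ under rescaling of $t$. We have
$$
R_k(L,w)=H^0(X,\CE_{k,w}\otimes L)
$$
for vector bundles $\CE_{k,w}$ on $X$. These are independent of $k$ for $k\ge w$, so $k=\infty$ also makes sense. Define
\begin{equation}
\Psi_k(L)=\big((k)_q!\big)^r\sum_{w\ge0}q^w\dim R_k(L,w).
\end{equation}
For $X=\PP^\ell$, $\Lambda={\rm Pic}\,X$ and $k=\infty$, the sum is the specialized $q$-Whittaker function of \cite{GLO} at $z_i=1$.

In local coordinates $z_a$ on $Y$, a function on $Y_k$ is a polynomial in the Taylor coefficients $z_{a,j}$, $1\le j\le k$. Under a change of coordinates, $z_{a,j}$ transforms by the Jacobian matrix, plus a polynomial in coefficients of lower order. Let $l_j$ be the degree in the coefficients of order $j$. Order the vectors $l=(l_1,\dots,l_k)$ lexicographically, starting with $l_k$. This gives the Green--Griffiths filtration \cite{GG} of $\CE_{k,w}$, with quotients
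$$
S^lV={\rm Sym}^{l_1}V\otimes\cdots\otimes{\rm Sym}^{l_k}V,\qquad \textstyle\sum_jjl_j=w .
$$
The top term of a nonzero $F\in R_k(L,w)$ is a section of some $S^lV\otimes L$. We call it the symbol of $F$.

\subsection{The semigroup of values}

Fix a point $o\in X$ and a regular system of parameters $y_1,\dots,y_n$ at $o$. Fix local generators $u_1,\dots,u_\rho$ at $o$ of the basic line bundles, and write $u^L$ for the resulting generator of $L$. For $0\ne g\in\CO_{X,o}$, let $\nu(g)\in\NN^n$ be the lexicographically smallest exponent in its Taylor series.

The forms $(\theta_1,\dots,\theta_r)=(dy_i/y_i,\,du_a/u_a)$ are a rational frame of $V$. Choose a very ample $A\in\Lambda$ and $0\ne s\in H^0(X,A)$ with the following properties:
\begin{itemize}
\item $V\otimes A$ is globally generated;
\item on $\{s\ne0\}$, all $y_i$ and $u_a$ are invertible and $\theta$ is a frame;
\item multiplication of the components in the frame $\theta$ by $s$ defines an injection of sheaves
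\begin{equation}\label{emb}
V\hookrightarrow A^{\oplus r}.
\end{equation}
\end{itemize}

Write the symbol of $F$ as $u^L\sum_\xi F_\xi\,\theta^\xi$. Here $\xi=(\xi_{a,j})\in\NN^{rk}$, and $\xi_{a,j}$ is the exponent of $\theta_a$ in the $j$-th factor. The coefficients $F_\xi$ lie in $\CO_{X,o}$. Put $\nu(F)=\min_\xi\nu(F_\xi)$, and let $\xi(F)$ be the lexicographically largest $\xi$ attaining this minimum. Let
$$
\Sigma_k\subset\Lambda\times\NN^n\times\NN^{rk}
$$
be the set of all values $(L,\nu(F),\xi(F))$. We write $w(\xi)=\sum j\,\xi_{a,j}$.

\begin{lem}\label{semi}
The set $\Sigma_k$ is a semigroup which generates the group $\Lambda\times\ZZ^n\times\ZZ^{rk}$. The number of its elements with given $L$ and $w(\xi)=w$ is $\dim R_k(L,w)$. Its elements satisfy $|\nu|\le C(|L|+w(\xi))$.
\end{lem}

\pf Symbols are multiplicative, and so are their leading monomials. Hence values are additive. If two elements have the same value, their leading monomials cancel in a linear combination. This gives the statement about dimensions.

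The ring $R_k[1/s]$ contains the $u_a$, the $y_i$, and the Taylor coefficients of positive order of $\log y_i(t)$ and $\log u_a(t)$. The values of these functions are the standard basis of the lattice.

Finally, by \eqref{emb}, $s^{\sum l_j}u^LF_\xi$ is a global section of $L+(\sum l_j)A$. On sections of a line bundle $M$ one has $|\nu|\le C|M|$, by the boundedness of Newton--Okounkov bodies \cite{LM}. $\Box$

\medskip
Let $\Co_k$ be the closed convex cone spanned by $\Sigma_k$. In particular $\Co_0\subset\Lambda_\RR\times\RR^n$. Its fibre over an ample class $\omega$ is the Newton--Okounkov body $\Delta(\omega)$, which has volume $\omega^n/n!$ \cite{LM}.

Let $\xi_{a,j}$ now be independent exponential random variables with means $1/j$. For $p\in\Lambda_\RR\times\RR^n$ put
$$
g_k(p)=\Prob\big((p,\xi)\in\Co_k\big)\in[0,1].
$$
By Pr\'ekopa's theorem \cite{Pr}, which says that marginals of log-concave functions are log-concave, $g_k$ is log-concave. We normalize Lebesgue measure by the lattice $\Lambda\times\ZZ^n$, and use a Euclidean norm for which the two factors are orthogonal.

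\begin{lem}\label{count}
Fix $k<\infty$. As $\hbar\to0$, the measures
$$
\mu_{k,\hbar}=\hbar^r\big((k)_q!\big)^r\sum_{(L,\nu,\xi)\in\Sigma_k}q^{w(\xi)}\,\delta_{(\hbar L,\hbar\nu)}
$$
converge to $g_k(p)\,dp$ on compactly supported continuous functions. Moreover, for $\phi\in C_c(\Lambda_\RR)$,
\begin{equation}\label{marg}
\lim_{\hbar\to0}\ \hbar^\rho\sum_L\phi(\hbar L)\,\hbar^n\Psi_k(L)=\iint\phi(\alpha)\,g_k(\alpha,x)\,dx\,d\alpha .
\end{equation}
\end{lem}

\pf A semigroup which generates a lattice contains all sufficiently distant lattice points of any closed strongly convex cone lying, apart from the origin, in the interior of its own cone \cite[Theorem 1.6]{KK}. So in a given compact subset of the interior of $\Co_k$, the set $\hbar\Sigma_k$ agrees with the rescaled lattice for small $\hbar$.

The boundary of $\Co_k$ has measure zero, and $(k)_q!\sim k!\,\hbar^k$. The sums are therefore Riemann sums for the density $k!^re^{-w(\xi)}$ on $\Co_k$. This density controls the tails in $\xi$. By the last assertion of Lemma \ref{semi} it also controls the tails in $x$, which gives \eqref{marg}. $\Box$

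\medskip
The renormalization is a translation by the vector
$$
\mathbf e=(c_1,\one),\qquad \one=(1,\dots,1).
$$
We put $f_0=g_0$, the indicator function of $\Co_0$, and for $k\ge1$
\begin{equation}
f_k(p)=g_k(p+\mathbf e\log k),\qquad Z_k(\omega)=\int_{\RR^n}f_k(\omega,x)\,dx .
\end{equation}

\section{Jets of high order}

In this section we show that the Taylor coefficients of orders $k+1,\dots,m$ act approximately as a twist by a power of $K$.

For a partition $\lambda=(\lambda_1\ge\dots\ge\lambda_r\ge0)$, let $S_\lambda$ be the Schur functor and $s_\lambda$ the Schur function. Put $D_\lambda=\dim S_\lambda\CC^r$ and $\lambda'=(\lambda_a-\lambda_r)_a$. Then
$$
S_\lambda V=K^{\otimes\lambda_r}\otimes S_{\lambda'}V .
$$
Let $0\le k<m\le\infty$. By the Cauchy identity, the graded multiplicity of $S_\lambda\CC^r$ in $\bigotimes_{j=k+1}^m{\rm Sym}^\bullet\CC^r$ is $s_\lambda(q^{k+1},\dots,q^m)$, where the $j$-th factor is generated in weight $j$. Hence
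$$
\Prob_{k,m}(\lambda)=D_\lambda\,s_\lambda(q^{k+1},\dots,q^m)\prod_{j=k+1}^m(1-q^j)^r
$$
is a probability measure. Define
$$
h_{k,m}=\hbar\sum_{j=k+1}^m\frac{q^j}{1-q^j},\qquad
\varepsilon(\lambda)=\hbar|\lambda'|+|\hbar\lambda_r-h_{k,m}| .
$$
We write $\beta_k(u)$ for any function of the form $C\exp\big(-c(k+1)\min(u,u^2)\big)$.

\begin{lem}\label{conc}
For all $u>0$ we have $\Prob_{k,m}(\varepsilon\ge u)\le\beta_k(u)$, uniformly in $m$ and $\hbar$.
\end{lem}

\pf Given $\lambda$, choose a weight $\mu$ of $S_\lambda\CC^r$ uniformly at random, counting multiplicities. Then $\mu$ is distributed as the weight of a random monomial. So $\mu_a=\sum_jN_{a,j}$, where the $N_{a,j}$ are independent and $\Prob(N_{a,j}=i)=(1-q^j)q^{ji}$. The mean of $\hbar\mu_a$ is $h_{k,m}$. For $|\tau|\le j/2$,
$$
\frac{d^2}{d\tau^2}\log\Exp\,e^{\tau\hbar N_{a,j}}=\frac{\hbar^2}{4\sinh^2\big((j-\tau)\hbar/2\big)}\le\frac4{j^2}.
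$$
Summing over $j>k$ gives
$$
\log\Exp\,e^{\tau(\hbar\mu_a-h_{k,m})}\le\frac{4\tau^2}{k+1},\qquad|\tau|\le\frac{k+1}2 .
$$
By Chernoff's inequality,
\begin{equation}\label{chern}
\Prob\big(|\hbar\mu_a-h_{k,m}|\ge u\big)\le\beta_k(u).
\end{equation}

It remains to pass from $\mu$ to $\lambda$. Put $\delta=\lambda_1-\lambda_r$. Let $\bar\lambda$ be the traceless part of $\lambda$, and let $\varrho$ be the half-sum of positive roots. Computing the trace form of $S_\lambda\CC^r$ by the Casimir operator of $\mathfrak{sl}_r$, we get
$$
\Exp\big((\mu_1-\mu_2)^2\,\big|\,\lambda\big)=\frac{2(\bar\lambda,\bar\lambda+2\varrho)}{r^2-1}\ge\frac{\delta^2}{r^2}.
$$
On the other hand $|\mu_1-\mu_2|\le\delta$. Hence, given $\lambda$, the event $|\mu_1-\mu_2|\ge\delta/2r$ has probability at least $1/2r^2$. Therefore
$$
\Prob(\hbar\delta\ge u)\le2r^2\,\Prob\big(\hbar|\mu_1-\mu_2|\ge u/2r\big)\le\beta_k(u).
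$$
Since $|\lambda'|\le r\delta$ and $0\le\mu_1-\lambda_r\le\delta$, the lemma follows from this and \eqref{chern}. $\Box$

\begin{prop}\label{mono}
For $0\le k<m<\infty$ there is a random vector $\zeta\in\Lambda_\RR\times\RR^n$ such that $\Prob(|\zeta|\ge u)\le\beta_k(u)$ for all $u>0$, and
\begin{equation}\label{monoeq}
f_m(p)\le\Exp\,f_k(p-\zeta)\qquad\text{for almost all }p .
\end{equation}
\end{prop}

\pf Split $l=(l',l'')$, where $l''=(l_{k+1},\dots,l_m)$. Taking top terms with respect to $l''$ embeds each graded piece of $R_m(L,w)$ in
$$
H^0\big(X,\ \CE_{k,w'}\otimes S^{l''}V\otimes L\big),\qquad w'=w-\textstyle\sum_{j>k}jl_j .
$$
The number of elements of $\Sigma_m$ with given $L,l',l'',\nu$ is the dimension of a graded piece of the image, filtered first by $l'$ and then by $\nu$.

Decompose $S^{l''}\CC^r$ into irreducible representations, and choose a basis compatible with this decomposition. Together with $\theta$, it gives a rational frame of $S^{l''}V$. This frame differs from the monomial frame by a constant matrix, so it may be used to compute $\nu$.

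By \eqref{emb}, each summand $S_\lambda V$ embeds in $D_\lambda$ copies of the line bundle $\lambda_rK+|\lambda'|A$. The form $\theta_1\wedge\dots\wedge\theta_r$ is a local generator of $K$ divided by $y_1\cdots y_n$. So this embedding changes the pair $(L,\nu)$ of each component by
$$
-\lambda_r\,\mathbf e+|\lambda'|\,\mathbf e_0,\qquad\mathbf e_0=\big(A,\nu(s/u^A)\big).
$$
Our graded piece thus becomes a subspace of a direct sum of spaces $R_k(\,\cdot\,,w')$, with the filtration induced by their shifted filtrations. The graded dimensions of a subspace are at most those of the ambient space. Summing with the weights $q^w$, we obtain for $0\le\phi\in C_c$
$$
\int\phi\,d\mu_{m,\hbar}\le\Exp_{k,m}\int\phi\big(p+\hbar\lambda_r\mathbf e-\hbar|\lambda'|\mathbf e_0\big)\,d\mu_{k,\hbar}(p).
$$

Now let $\hbar\to0$. Then $h_{k,m}\to h=\sum_{k<j\le m}1/j$. By Lemma \ref{conc}, the vector $(\hbar\lambda_r-h)\mathbf e-\hbar|\lambda'|\mathbf e_0$ converges in law along a subsequence. Its limit $\zeta'$ has tails bounded by $\beta_k$.

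The measure $\mu_{k,\hbar}$ is at most $\hbar^r$ times the counting measure of the rescaled lattice. So the inner integral is uniformly bounded and equicontinuous as a function of the shift. Lemma \ref{count} now gives
$$
g_m(p)\le\Exp\,g_k(p-h\mathbf e-\zeta')\qquad\text{for almost all }p .
$$
Finally, $|h-\log(m/k)|\le1/k$ if $k\ge1$, and $|h-\log m|\le1$ if $k=0$. A shift of this size is absorbed by the constants in $\beta_k$. $\Box$

\section{Semi-infinite Riemann--Roch theorem}

Let $\chi_k(L)$ be defined like $\Psi_k(L)$, with $H^0$ replaced by the Euler characteristic. The Green--Griffiths filtration and the Riemann--Roch--Hirzebruch theorem give
\begin{equation}\label{rrh}
\chi_k(L)=\int_Xe^{L}\,{\rm Td}_X\prod_{i=1}^n\prod_{j=1}^k\frac{1-q^j}{1-q^je^{-\delta_i}} .
\end{equation}
For $k=\infty$ the product is the $q$-Gamma class which appears in \cite{GLO}. We show that this formula computes the number of sections, up to an error which is small uniformly in $k$ and $q$.

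\begin{lem}\label{coh}
There is an integer $b$ such that the following hold for all partitions $\lambda$ and all $M\in\Lambda$.
\begin{enumerate}
\item[(a)] If $M-(b+|\lambda|)A$ is nef, then $H^i(X,S_\lambda V\otimes M)=0$ for $i>0$.
\item[(b)] $h^i(X,S_\lambda V\otimes M)\le C\,D_\lambda\,(1+|\lambda|+|M|)^n$ for all $i$.
\end{enumerate}
\end{lem}

\pf (a) Let $\pi:{\rm Fl}\to X$ be the full flag bundle of $V$. By the Borel--Weil theorem, $S_\lambda(V\otimes A)=R\pi_*\mathcal L_\lambda$ for a line bundle $\mathcal L_\lambda$. It is nef because $V\otimes A$ is globally generated. Choose $b$ so that $b\pi^*A-K_{\rm Fl}$ is ample, and apply the Kodaira vanishing theorem on ${\rm Fl}$.

(b) We use induction on dimension, restricting $V$, $A$ and $\Lambda$ to a smooth divisor $H\in|A|$. The case of dimension zero is clear. For $F=S_\lambda V\otimes M$ and $i\ge1$,
$$
h^i(F)\le h^i(F\otimes A)+h^{i-1}\big((F\otimes A)|_H\big),\qquad
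h^0(F)\le h^0(F\otimes A^{-1})+h^0(F|_H).
$$
Iterate each inequality $C(1+|\lambda|+|M|)$ times. The remaining term on $X$ vanishes in the first case by (a). It vanishes in the second case because $V$, as a subsheaf of a sum of copies of a fixed multiple of $A$, has $S_\lambda V\otimes M\otimes A^{-j}$ contained in a sum of negative line bundles for such $j$. Each term on $H$ is at most $CD_\lambda(1+|\lambda|+|M|)^{n-1}$. $\Box$

\medskip
For $\omega\in\Lambda_\RR$, let $d(\omega)$ be the distance from $\omega$ to the set of classes which are not ample.

\begin{te}\label{RR}
Let $1\le k\le\infty$ and $L\in\Lambda$, and put $\omega=\hbar L-h_{0,k}\,c_1$. Then
$$
\hbar^n\,\big|\Psi_k(L)-\chi_k(L)\big|\le C(1+|\omega|)^n\,e^{-c\,d(\omega)} .
$$
\end{te}

\pf The difference is bounded by the contribution of higher cohomology. This in turn is bounded by the higher cohomology of the quotients of the filtration. Decomposing them into Schur functors, we get
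$$
|\Psi_k(L)-\chi_k(L)|\le\Exp_{0,k}\Big[D_\lambda^{-1}\sum_{i>0}h^i\big(X,\,S_{\lambda'}V\otimes M_\lambda\big)\Big],\qquad M_\lambda=L+\lambda_rK .
$$
We have $\hbar M_\lambda=\omega+(h_{0,k}-\hbar\lambda_r)c_1$. Hence $\hbar\big(M_\lambda-(b+|\lambda'|)A\big)$ lies within $C(1+\varepsilon)$ of $\omega$.

By Lemma \ref{coh}, the expression in square brackets vanishes unless $C(1+\varepsilon)\ge d(\omega)$. It is always at most $C\hbar^{-n}(1+|\omega|+\varepsilon)^n$. By Lemma \ref{conc} with $k=0$, the variable $\varepsilon$ has a uniform exponential tail. The Cauchy--Schwarz inequality finishes the proof. $\Box$

\medskip
Multiplying \eqref{rrh} by $\hbar^n$ amounts to multiplying every class of degree two by $\hbar$. So, for fixed $k<\infty$ and $\hbar L\to\alpha$,
\begin{equation}\label{chilim}
\hbar^n\chi_k(L)\ \longrightarrow\ \int_Xe^{\alpha}\prod_{i=1}^n\prod_{j=1}^k(1+\delta_i/j)^{-1},
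\end{equation}
locally uniformly in $\alpha$. Gauss's product for the $\Gamma$-function gives
\begin{equation}\label{gauss}
e^{c_1\log k}\prod_{i=1}^n\prod_{j=1}^k(1+\delta_i/j)^{-1}=\Ga_X+O(1/k).
\end{equation}

\begin{rem}\rm
For $n\ge2$, the proofs of Lemma \ref{conc} and Theorem \ref{RR} apply equally to the jets of $X$ itself, with $V=\Omega_X$ and $r=n$. The bundles are then the Green--Griffiths bundles $E^{GG}_{k,w}$. Suppose that $K_X$ is ample, and take $L=0$. We find that, as $\hbar\to0$, all limit points of
$$
\hbar^n\big((k)_q!\big)^n\sum_wq^w\,h^0(X,E^{GG}_{k,w})
$$
equal $\int_X\Ga_X\,e^{K_X\log k}+O(k^{-c})$. The leading term $K_X^n(\log k)^n/n!$ is the one found by Demailly \cite{De}. The Gamma class gives all the lower powers of $\log k$.
\end{rem}

\section{Superpotential and $\Gamma$-genus}

We can now pass to the limit $k\to\infty$.

\begin{te}\label{main}
Let $X$ be a complex projective manifold, with the data fixed in Section 1.
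\begin{enumerate}
\item[(i)] There is a unique lower semicontinuous convex function $W:\Lambda_\RR\times\RR^n\to[0,\infty]$, finite on some open set, such that $f_k\to e^{-W}$ almost everywhere.
\item[(ii)] The integral
$$
Z(\omega)=\int_{\RR^n}e^{-W(\omega,x)}\,dx
$$
is finite and log-concave in $\omega$. For almost all $\omega$ it equals $\lim_kZ_k(\omega)$, and so does not depend on the choice of $o,y,u$.
\item[(iii)] For every ample $\omega$ there is $c_\omega>0$ such that
$$
Z(t\omega)=\int_X\Ga_X\,e^{t\omega}+O(e^{-c_\omega t}),\qquad t\to+\infty .
$$
\item[(iv)] For ample $\omega$, as $t\to+\infty$, $W(t\omega,tx)$ tends to $0$ if $x$ is in the interior of $\Delta(\omega)$, and to $\infty$ if $x\notin\Delta(\omega)$. Moreover, $W(\omega,x)\ge c\,e^{-x_i}-C$ for all $\omega$, $x$ and $i$.
\end{enumerate}
\end{te}

\pf The functions $-\log f_k$ are convex and nonnegative. Any subsequence of them has an epi-convergent subsequence. Its limit $W$ is convex and lower semicontinuous, and the convergence is pointwise away from the boundary of the convex set $\{W<\infty\}$ \cite[Theorems 7.6 and 7.17]{RW}. In particular it holds almost everywhere.

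Let $0\le\phi\in C_c$ and $m>k$. Since $f_k\le1$, Proposition \ref{mono} gives
$$
\int\phi f_m\le\int\phi f_k+\Exp\,\|\phi(\cdot+\zeta)-\phi\|_{L^1}.
$$
The last term tends to zero as $k\to\infty$, uniformly in $m$. Hence $\limsup_m\int\phi f_m\le\liminf_k\int\phi f_k$. So all subsequential limits $f=e^{-W}$ agree almost everywhere.

Proposition \ref{mono} also shows that, almost everywhere,
\begin{equation}\label{tail}
f_m(p)\le\beta_k\big({\rm dist}(p,{\rm supp}\,f_k)\big)\quad(m>k),\qquad
f(p)\le\beta_k\big({\rm dist}(p,{\rm supp}\,f_k)\big).
\end{equation}
Take $k=0$, and recall that $\Co_0\subset\{|x|\le C|\omega|\}$. We get a majorant which is integrable in $x$, locally uniformly in $\omega$. Therefore $Z_k\to Z$ almost everywhere along our subsequence. The function $Z$ is log-concave by Pr\'ekopa's theorem.

Next combine \eqref{marg}, Theorem \ref{RR} and \eqref{chilim} at $\alpha=\omega+c_1\log k$. As $\hbar\to0$, the number $h_{0,k}$ tends to $\log k+O(1)$. Thus, for almost all $\omega$,
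$$
\Big|Z_k(\omega)-\int_Xe^{\omega+c_1\log k}\prod_{i,j}(1+\delta_i/j)^{-1}\Big|\le C(1+|\omega|)^ne^{-c\,d(\omega)} .
$$
By \eqref{gauss},
\begin{equation}\label{est}
\Big|Z(\omega)-\int_X\Ga_Xe^\omega\Big|\le C(1+|\omega|)^ne^{-c\,d(\omega)}\qquad\text{for almost all }\omega .
\end{equation}

It follows that $Z>0$ almost everywhere near $t\omega$, when $\omega$ is ample and $t$ is large. Being log-concave, $Z$ is continuous there. So \eqref{est} holds at these points, which proves (iii).

It also follows that $\{W<\infty\}$ has nonempty interior. A lower semicontinuous convex function with this property is continuous in the interior, and its boundary values are limits along segments from the interior. It is therefore determined by its values almost everywhere. Thus $W$ is independent of the subsequence, and the whole sequence converges. For the same reason the bound \eqref{tail} for $f$ holds everywhere. This proves (i) and (ii).

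We turn to (iv). The assertion for $x\notin\Delta(\omega)$ is \eqref{tail} with $k=0$. The same bound shows that the integral of $f(t\omega,tx)$ over $x\notin\Delta(\omega)$ tends to zero. By (iii),
$$
\int f(t\omega,tx)\,dx=t^{-n}Z(t\omega)\ \longrightarrow\ \omega^n/n!={\rm vol}\,\Delta(\omega).
$$
As $f\le1$, we conclude that $f(t\omega,t\,\cdot)\to1$ in measure on $\Delta(\omega)$. For large $t$, a given interior point is then the midpoint of two points where this function is close to $1$. Log-concavity gives the pointwise limit.

Finally, ${\rm supp}\,f_k\subset\{x_i\ge-\log k\}$. For $x_i\le-1$, apply \eqref{tail} with $k=\lfloor e^{-x_i-1}\rfloor$. The distance is at least $1$, so $W\ge c\,e^{-x_i}-C$. For $x_i>-1$ this follows from $W\ge0$. $\Box$

\begin{rem}\rm
For a product $X'\times X''$ with product data we have $R_k=R_k'\otimes R_k''$. Products of bases adapted to the filtrations form an adapted basis. Hence $W=W'+W''$ and $Z=Z'Z''$. So $Z$ is a multiplicative, nonnegative refinement of the $\Gamma$-genus. For a Calabi--Yau threefold, part (iii) reads
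$$
Z(t\omega)=\tfrac16\,\omega^3t^3-\zeta(2)\,(c_2\cdot\omega)\,t-\zeta(3)\,\chi_{\rm top}(X)+O(e^{-c_\omega t}).
$$
\end{rem}

\section{Fano manifolds and the class one condition}

In this section $X$ is Fano and $\Lambda=\ZZ c_1$, with $|c_1|=1$. We write $Z(t)$ for $Z(tc_1)$. A rational curve $\gamma:\PP^1\to X$ is called free if $\gamma^*TX$ is globally generated. We use two standard facts. Free curves cover a dense subset of $X$, and every rational curve through a very general point is free \cite[II.3.11, V.1.6]{Ko}.

\begin{te}\label{fano}
For every Fano manifold, $Z(t)>0$ for all real $t$, and
$$
c\,\exp(-Ce^{-t})\le Z(t)\le C\exp(-c\,e^{-t}),\qquad t\le0 .
$$
\end{te}

The lower bound needs a supply of functions of small degree on $Y_k$. We find them by comparing jets with polynomial curves.

Let $a_1,\dots,a_N$ be homogeneous generators of the anticanonical ring $R_0$, of degrees $d_i\ge1$. They embed $\widehat X={\rm Spec}\,R_0=Y\cup\{0\}$ in $\CC^N$. Let $D$ bound the $d_i$ and the degrees of a set of homogeneous equations of $\widehat X$. Fix $\hat p\in Y$ over a very general point $p\in X$.

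The fibre $B\simeq\CC^{rk}$ of $Y_k$ over $\hat p$ is a closed subvariety of the affine space with coordinates $a_{i,j}$, $1\le j\le k$. The function $a_{i,j}$ has degree $d_i$ and weight $j$. Call $j/d_i$ its slope. Let $B_\sigma\subset B$ be the locus where all coordinates of slope greater than $\sigma$ vanish.

\begin{lem}\label{dim}
If $0\le\sigma\le k/D$, then $\dim B_\sigma\le\sigma+1$.
\end{lem}

\pf A point of $B_\sigma$ is a collection of polynomials $a_i(t)$ with $\deg a_i\le d_i\sigma$. Substituted in an equation of $\widehat X$, they give a polynomial of degree at most $k$ which vanishes modulo $t^{k+1}$. This polynomial is zero. So $a(t)$ is a polynomial curve in $\widehat X$ with $a(0)=\hat p$.

Such a curve is determined by a map $\gamma:\PP^1\to X$ with $\gamma(0)=p$, together with a rational section $\varphi$ of $\gamma^*K$. These satisfy $a_i(t)=\varphi^{d_i}\gamma^*a_i$. At every point of $\PP^1$, some $\gamma^*a_i$ does not vanish. Hence $\varphi$ is regular on $\mathbb A^1$, and has a pole of order at most $e=\lceil\sigma\rceil$ at infinity.

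Put $m=\deg\gamma^*c_1$, so that $m\le e$. Since $\gamma$ is free or constant, the maps of degree $m$ with $\gamma(0)=p$ form a family of dimension $h^0(\gamma^*TX(-1))=m$. The sections $\varphi$ with the prescribed value at $0$ form a family of dimension $e-m$. So $\dim B_\sigma\le e$. $\Box$

\begin{lem}\label{basis}
There is a constant $C_0$ with the following property. For every $k\ge1$, the ring $\CO(B)$ has a basis $\mathcal M$ of monomials in the $a_{i,j}$ such that, for all $t\in\RR$,
$$
\liminf_{\hbar\to0}\ \big((k)_q!\big)^r\sum_{\substack{M\in\mathcal M\\ \hbar\deg M\le t+\log k}}q^{w(M)}\ \ge\ \frac14\Big(1-\frac{e^{C_0-t}}k\Big)_+^k .
$$
\end{lem}

\pf List the variables in order of increasing slope. Order monomials first by weight and then reverse lexicographically. The ideal $I$ of $B$ is homogeneous for the weight. Let $\mathcal M$ be the set of standard monomials, that is, those not in the initial ideal ${\rm in}\,I$.

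If $J$ is generated by a final segment of the variables, then ${\rm in}(I+J)={\rm in}\,I+J$ \cite[Proposition 15.12]{Ei}. Let $\Pi$ be a coordinate subspace contained in the zero set of ${\rm in}\,I$. It follows that $\Pi$ has at most $\dim B_\sigma$ coordinates of slope at most $\sigma$. By Lemma \ref{dim}, the slopes $\sigma_1\le\sigma_2\le\cdots$ of the coordinates of $\Pi$ satisfy
\begin{equation}\label{slopes}
\sigma_1\ge1/D,\qquad\sigma_i\ge\min(i-1,\,k/D).
\end{equation}

The set $\mathcal M$ is a finite disjoint union of pieces (a Stanley decomposition). Each piece consists of a fixed monomial multiplied by all monomials in the coordinates of such a subspace $\Pi$. The Hilbert series of $\CO(B)$ is $((k)_q!)^{-r}$, so the weights $((k)_q!)^rq^{w(M)}$ form a probability measure on $\mathcal M$.

As $\hbar\to0$, the pieces with $\dim\Pi<rk$ have vanishing mass. On each remaining piece, $\hbar\deg M$ converges in law to
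$$
\tau_\Pi=\sum_{i=1}^{rk}\eta_i/\sigma_i ,
$$
where the $\eta_i$ are independent exponential variables of mean $1$. By \eqref{slopes}, $\tau_\Pi$ is stochastically bounded by a sum of three independent variables,
$$
D\eta_0+\sum_{i=1}^k\frac{\eta_i}i+\frac Dk\sum_{i=1}^{rk}\eta_i' .
$$
The first is at most $D$ with probability at least $1/2$. The third is at most $2Dr$ with probability at least $1/2$. The second has the law of the maximum of $k$ such exponential variables, so
\begin{equation}\label{max}
\Prob\Big(\sum_{i=1}^k\eta_i/i\le y\Big)=(1-e^{-y})_+^k .
\end{equation}
The lemma follows, with $C_0=D+2Dr$. $\Box$

\medskip
\noindent{\it Proof of Theorem \ref{fano}}: The monomials in $\mathcal M$ of weight $w$ are global sections of twists of $\CE_{k,w}$. They are linearly independent in the fibre at $p$, and hence over the function field of $X$. Therefore
$$
\dim R_k(mc_1,w)\ \ge\sum_{M\in\mathcal M,\ w(M)=w}h^0\big(X,(m-\deg M)c_1\big).
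$$
Let $\hbar m\to t+\log k$, and keep only the terms with $\hbar(m-\deg M)\ge1$. Each of them is at least $(c_1^n/n!+o(1))\hbar^{-n}$. By \eqref{marg} and Lemma \ref{basis}, for almost all $t$,
$$
Z_k(t)\ge\frac{c_1^n}{4\,n!}\Big(1-\frac{e^{C_0+1-t}}k\Big)_+^k .
$$
Letting $k\to\infty$, we get $Z(t)\ge c\exp(-Ce^{-t})$ for almost all $t$. By log-concavity this holds for all $t$.

For the upper bound, restrict $V^\vee$ to a free curve. It is an extension of a globally generated bundle by a trivial one, so it is globally generated. Hence $S^lV\otimes L$ has no sections on free curves when $L$ is a negative multiple of $c_1$. So $R_k(L,w)=0$ for such $L$, and
$$
{\rm supp}\,f_k\subset\{t\ge-\log k\}.
$$
For $t\le-1$, the bound \eqref{tail} with $k=\lfloor e^{-t-1}\rfloor$ gives $f(t,x)\le C\exp(-ce^{-t})$. For $t\le0$, the same bound with $k=0$ gives $f(t,x)\le Ce^{-c|x|}$. Take the geometric mean of the two estimates and integrate over $x$. On $-1\le t\le0$ the second estimate suffices. $\Box$

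\section{Givental and Mellin--Barnes integrals}

In this section we compute $W$ and $Z$ in two cases where the mirror is known.

Let $X$ be toric, with invariant prime divisors $D_1,\dots,D_r$, and let $\Lambda={\rm Pic}\,X$. Let $o$ be the fixed point $D_1\cap\dots\cap D_n$, and let the $y_i$ be the toric coordinates at $o$. For the $u_a$ take the canonical sections of $D_{n+1},\dots,D_r$. Define linear coordinates $t_1,\dots,t_r$ on $\Lambda_\RR\times\RR^n$ by
$$
\omega=\sum_it_iD_i,\qquad x=(t_1,\dots,t_n).
$$

\begin{prop}\label{toric}
For every projective toric manifold, $W=\sum_{i=1}^re^{-t_i}$.
\end{prop}

\pf The space $Y$ is open in $\CC^r$, with coordinates $a_i$, and its complement has codimension at least two. The same is then true of $Y_k\subset\CC^{r(k+1)}$. Hence $R_k$ is the polynomial ring in the $a_{i,j}$, $0\le j\le k$.

Consider a monomial $\prod a_{i,j}^{m_{ij}}$, and put $m_i=\sum_jm_{ij}$. Its symbol is $\prod a_i^{m_i}$ times a monomial in the forms $da_i/a_i$. These forms differ from $\theta$ by a constant invertible matrix. So distinct monomials have linearly independent leading terms, and the pair $(L,\nu)$ has coordinates $t_i=m_i$.

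By Lemma \ref{count} and \eqref{max}, $g_k=\prod_i(1-e^{-t_i})_+^k$. All coordinates $t_i$ of $\mathbf e$ equal $1$. Therefore
$$
f_k=\prod_i\big(1-e^{-t_i}/k\big)_+^k\ \longrightarrow\ \exp\Big(-\sum_ie^{-t_i}\Big).\qquad\Box
$$

This is Givental's superpotential. For toric Fano manifolds, Iritani \cite{Ir1} proved that its integral $Z$ is the $\Gamma$-central charge of $\CO_X$. For $X=\PP^\ell$ we have $\omega=\sum t_i$, and a Laplace transform in $\omega$ gives
$$
\int_{\RR^\ell}e^{-W+\sum\lambda_it_i}\,dx=\frac1{2\pi\imath}\int_{{\rm Re}\,s=\sigma}e^{s\omega}\prod_{i=1}^{\ell+1}\Gamma(s-\lambda_i)\,ds,\qquad\sigma>\max_i{\rm Re}\,\lambda_i .
$$
Up to normalization, this is the Whittaker function $f_*$ of Problem 4.1 in \cite{GLO}.

\begin{prop}\label{ci}
Let $X\subset\PP^N$ be a smooth complete intersection of degrees $d_1,\dots,d_p\ge2$, of index $\iota=N+1-\sum d_b\ge2$. Let $\Lambda=\ZZ H$, where $H$ is the hyperplane class. Then, for $\sigma>0$,
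\begin{align*}
Z(tH)&=\frac1{2\pi\imath}\int_{{\rm Re}\,s=\sigma}e^{st}\,\frac{\Gamma(s)^{N+1}}{\prod_b\Gamma(d_bs)}\,ds\\
&=\int_X\Ga_X\sum_{d\ge0}e^{t(H-d)}\,\frac{\prod_b\prod_{j=1}^{d_bd}(d_bH-j)}{\prod_{j=1}^d(H-j)^{N+1}} .
\end{align*}
\end{prop}

\pf The cone $\widehat X=Y\cup\{0\}$ is a normal complete intersection. It is terminal, because the blow-up of the vertex has discrepancy $\iota-1>0$. A normal locally complete intersection variety is terminal if and only if all its jet schemes are normal \cite[Theorem 1.3]{EM}. So the jet scheme $\widehat X_k$ is a normal complete intersection.

It is singular along the complement of $Y_k$, which therefore has codimension at least two. Hence $R_k=\CO(\widehat X_k)$, and
$$
\sum_{m,w}q^{sm+w}\dim R_k(mH,w)=\prod_{j=0}^k\frac{\prod_b(1-q^{d_bs+j})}{(1-q^{s+j})^{N+1}},\qquad s>0 .
$$
Multiply by $\hbar^r((k)_q!)^r$, where $r=N+1-p$, and let $\hbar\to0$. By \eqref{marg},
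$$
\int e^{-st}Z_k(tH)\,dt=k^{\iota s}\,k!^{\,r}\prod_{j=0}^k\frac{\prod_b(d_bs+j)}{(s+j)^{N+1}}\ \xrightarrow[k\to\infty]{}\ \frac{\Gamma(s)^{N+1}}{\prod_b\Gamma(d_bs)} .
$$
Both limits commute with the Laplace transform, since the transforms at neighbouring values of $s$ stay bounded. Inverting the transform gives the first formula. The second is the sum of the residues at $s=-d$. $\Box$

\medskip
By Givental's mirror theorem \cite{Gi}, the series in Proposition \ref{ci} is the $J$-function $J_X(\tau,z)$ at $\tau=-tH$, $z=-1$. In this case, then, the exponentially small terms in Theorem \ref{main}(iii) are exactly the Gromov--Witten corrections. The corresponding statement for a general Fano manifold is left open.

\begin{prob}\rm
Let $X$ be a Fano manifold, and let $\Lambda=\ZZ c_1$. Is $Z(\omega)=\int_X\Ga_X\,J_X(-\omega,-1)$?
\end{prob}

By Theorem \ref{main}, the two sides agree up to exponentially small terms at large radius. By Theorem \ref{fano}, the left side has the type of decay which Gamma conjecture I predicts for the right side.

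\begin{thebibliography}{GLO2}\small

\bibitem[AGIS]{AGIS} M.~Abouzaid, S.~Ganatra, H.~Iritani, N.~Sheridan, {\it The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. 24 (2020), 2547--2602.

\bibitem[Ca]{Ca} B.~Cadorel, {\it Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, arXiv:2604.19207; see also arXiv:1912.03952.

\bibitem[Ch]{Ch} C.~H.~Chow, {\it Gamma conjecture I for flag varieties}, preprint (2025).

\bibitem[De]{De} J.-P.~Demailly, {\it Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011), 1165--1207.

\bibitem[D+]{DG} B.~Dong, G.~Gao, B.~Guo, Z.~Sun, B.~Wu, S.-Y.~Xie, {\it Constructing rational curves via jets on projective varieties with non-nef canonical bundle}, arXiv:2609.28465.

\bibitem[EM]{EM} L.~Ein, M.~Musta\c t\u a, {\it Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. 126 (2004), 1355--1365.

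\bibitem[Ei]{Ei} D.~Eisenbud, {\it Commutative algebra with a view toward algebraic geometry}, Springer, 1995.

\bibitem[FWZ]{FWZ} B.~Fang, J.~Wang, Y.~Zhou, {\it Mirror symmetric Gamma conjecture for del Pezzo surfaces}, arXiv:2309.02154.

\bibitem[GGI]{GGI} S.~Galkin, V.~Golyshev, H.~Iritani, {\it Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016), 2005--2077.

\bibitem[G+]{GH} S.~Galkin, J.~Hu, H.~Iritani, H.-Z.~Ke, C.~Li, Z.~Su, {\it Revisiting Gamma conjecture I: counterexamples and modifications}, arXiv:2405.16979.

\bibitem[GI]{GI} S.~Galkin, H.~Iritani, {\it Gamma conjecture via mirror symmetry}, Adv. Stud. Pure Math. 83 (2019), 55--115.

\bibitem[GLO]{GLO} A.~Gerasimov, D.~Lebedev, S.~Oblezin, {\it On $q$-deformed $\mathfrak{gl}_{\ell+1}$-Whittaker function II}, Comm. Math. Phys. 294 (2010), 121--143.

\bibitem[GLO2]{GLO2} A.~Gerasimov, D.~Lebedev, S.~Oblezin, {\it Parabolic Whittaker functions and topological field theories I}, Commun. Number Theory Phys. 5 (2011), 135--201.

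\bibitem[Gi]{Gi} A.~Givental, {\it Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996), 613--663.

\bibitem[GG]{GG} M.~Green, P.~Griffiths, {\it Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980, 41--74.

\bibitem[Hu]{Hu} K.~Hugtenburg, {\it On the quantum differential equations for a family of non-K\"ahler monotone symplectic manifolds}, arXiv:2402.10867.

\bibitem[Ir1]{Ir1} H.~Iritani, {\it An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009), 1016--1079.

\bibitem[Ir2]{Ir2} H.~Iritani, {\it Mirror symmetric Gamma conjecture for Fano and Calabi--Yau manifolds}, arXiv:2307.15940.

\bibitem[KK]{KK} K.~Kaveh, A.~Khovanskii, {\it Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012), 925--978.

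\bibitem[KW]{KW} M.~Keyl, R.~Werner, {\it Estimating the spectrum of a density operator}, Phys. Rev. A 64 (2001), 052311.

\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LM]{LM} R.~Lazarsfeld, M.~Musta\c t\u a, {\it Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.

\bibitem[Lu]{Lu} R.~Lu, {\it The $\widehat\Gamma$-genus and a regularization of an $S^1$-equivariant Euler class}, J. Phys. A 41 (2008), 425204.

\bibitem[Me]{Me} J.~Merker, {\it Algebraic differential equations for entire holomorphic curves in projective hypersurfaces of general type: optimal lower degree bound}, Progr. Math. 308 (2015), 41--142.

\bibitem[Pr]{Pr} A.~Pr\'ekopa, {\it On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.

\bibitem[RW]{RW} R.~T.~Rockafellar, R.~J.-B.~Wets, {\it Variational analysis}, Springer, 1998.

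\end{thebibliography}
\end{document}
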